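\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[A testing estimate with applications]{A testing estimate with
applications to generalized Radon transforms of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that nonlinear Brascamp--Lieb inequalities may be tested, with an
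arbitrarily small loss, on polynomial images of a cube. This characterizes the
closure of the $L^p\to L^q$ type set of every smooth generalized Radon
transform, in all dimensions and codimensions. It also yields the optimal open
range for convolution with affine measure on smooth submanifolds.
\end{abstract}
\maketitle

This paper determines, up to the boundary, the exponents for which an average
over a smooth family of $k$-dimensional submanifolds of $\R^d$ maps $L^p$ to
$L^q$. Convolution operators give a first idea of the results.

Let $1\le k<d$. List the nonconstant monomials in $k$ variables by increasing
degree, let $l_1\le\dots\le l_d$ be the degrees of the first $d$ of them, and
put $D=l_1+\dots+l_d$. A piece of diameter $\rho$ of a $k$-dimensional
submanifold lies in a box of volume $O(\rho^D)$. Testing on such boxes and on
small balls, and using duality, one sees that convolution with a smooth measure
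on the submanifold can map $L^p$ to $L^q$ only if $(1/p,1/q)$ lies in the
convex hull of
\begin{equation}\label{trap}
(0,0),\quad(1,1),\quad\Big(\frac dD,\frac{d-k}D\Big),\quad
\Big(1-\frac{d-k}D,\,1-\frac dD\Big).
\end{equation}
For the moment curve Christ \cite{C1} proved boundedness in the interior of
this trapezoid. We obtain the interior for all $k$ and $d$ when the Taylor
coefficients of the submanifold are in general position, and for every smooth
submanifold when it carries its affine measure. Degenerate surfaces lead to
other polygons. For $(t_1,t_2,t_1^2,t_1t_2,t_1^3)$ in $\R^5$, for instance, the
vertices off the diagonal turn out to be $(3/7,2/7)$ and $(5/7,4/7)$.

Both facts come from a criterion for the general operator
\begin{equation}\label{radon}
\cR f(x)=\int_{\R^k}f(\gamma(x,t))\,\chi(x,t)\,dt .
\end{equation}
An $L^p\to L^q$ bound for $\cR$ compares the measure of an arbitrary set of
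points $(x,t)$ with the measures of its images under $x$ and $\gamma$. We prove
that only polynomial images of a cube need to be considered, and that the
measures may then be replaced by Jacobians. If $\gamma$ is real analytic, the
closure of the type set is cut out by linear inequalities whose coefficients
are orders of vanishing of Jacobians (Corollaries \ref{type} and
\ref{analytic}).

The regularity theory of \eqref{radon} is best developed for hypersurfaces and
for curves. These are the cases treated by Pramanik, Rogers and Seeger
\cite{PRS}, whose Calder\'on--Zygmund estimate turns sharp bounds at one scale
into endpoint Sobolev bounds; see \cite{KLO}, \cite{GMO} for later results on
curves. For general families the sharp exponents themselves have been missing,
even with no derivatives involved. Christ, Nagel, Stein and Wainger \cite{CNSW}
determined when there is some bound with $p<q$. The type set was found up to
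its boundary by Seeger \cite{Se} in the plane and by Tao and Wright \cite{TW}
for all families of curves; see also \cite{St}, \cite{CDSS}. For $k>1$ Christ
\cite{C2} raised the question whether semialgebraic sets of bounded complexity
are always nearly extremal. We answer it as far as the type set is concerned.
The closest earlier result is Gressman's testing theorem \cite{G3}, which he
has applied to several classes of examples in intermediate dimensions
\cite{G3}, \cite{G4}. It involves no loss, but concerns algebraic relations and
exponents on a scaling line, here $(d-k)/p=d/q$ or its dual. We allow all
smooth relations and all exponents, and do not decide what happens on the
boundary.

The general estimate, valid for any finite collection of smooth maps, is stated
and proved in \S\ref{testsect}. Its consequences are drawn in \S\ref{applsect}.

\section{A testing estimate}\label{testsect}

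Distances are measured in the maximum norm, $A^\delta$ is the open
$\delta$-neighborhood of $A$, and $I=[0,1]^n$. For a $C^1$ map $G:I\to\R^e$,
$e\le n$, let $J(G)$ be the largest absolute value attained on $I$ by an
$e\times e$ minor of $DG$. We use the convention $0^0=1$.

Let $U\subset\R^n$ be open, let $\pi_j:U\to\R^{n_j}$ be smooth maps with
$1\le n_j\le n$, and let $0\le c_j\le1$, for $j=1,\dots,m$. No rank or
curvature condition is imposed.

\begin{theorem}\label{main}
For $0<\eps<1$ there is an integer $N$, depending only on $n$ and $\eps$, with
the following property. Let $K\subset U$ be compact and let $g:U\to\R$ be
smooth. Then there are $C,\delta_0>0$ such that for $0<\delta<\delta_0$ and
every nonempty $\Omega\subset K$ one can find a polynomial map $\Phi:I\to U$ of
degree at most $N$ with
\begin{equation}\label{concl}
|\Omega^\delta|\prod_{j=1}^mJ(\pi_j\circ\Phi)^{c_j}
\le\delta^{-\eps}J(\Phi)\prod_{j=1}^m|(\pi_j\Omega)^\delta|^{c_j}
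\end{equation}
and
\begin{equation}\label{side}
J(\Phi)\ge\delta^{n+1},\qquad
\inf_{\Phi(I)}|g|\ge\inf_\Omega|g|-C\delta .
\end{equation}
\end{theorem}

The function $g$ serves only to handle weights.

In the proof we attach to a typical point of $\Omega$ a decreasing chain of
semialgebraic sets, indexed by $t\in[0,1]$. The set with index $t$ nearly
maximizes the mass it captures divided by the $t$th power of its volume. Each
step is a two-ends reduction in the sense of \cite{W}, \cite{TW}. The
resulting nonconcentration passes to all the images under the $\pi_j$, and
averaging in $t$ gives \eqref{concl}. The chain is a nonlinear substitute for a
Harder--Narasimhan filtration, or for the critical subspaces of \cite{BCCT}. We
keep track of it by entropy, as in \cite{CC}. The pigeonholing of complexity is
that of the strong regularity lemma \cite{AFKS}, and the passage to polynomial
maps follows an idea in \cite{KR}.

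A set has \emph{complexity} at most $\kappa$ if it is a Boolean combination of
at most $\kappa$ sets $\{P>0\}$, where the $P$ are real polynomials of degree
at most $\kappa$ with arbitrary coefficients. We use three standard facts. The
constants in them depend only on the dimensions, on $r$, and on the assumed
bounds.

\begin{itemize}
\item[(F1)] (Tarski--Seidenberg, see \cite{BPR}.) A set defined from sets of
bounded complexity by a first order formula of bounded length has bounded
complexity. A subset of $\R$ of bounded complexity is a union of boundedly many
intervals and points.
\item[(F2)] (See \cite{YC}.) If $S$ has bounded complexity and bounded
diameter, then $|S^\delta|\le|S|+C\delta$ for $\delta\le1$. If in addition
$\dim S\le e$, then the Hausdorff measure $\mathcal H^e(S)$ is at most $C$.
\item[(F3)] (Yomdin--Gromov, see \cite{PW}.) Let $r\in\N$. A nonempty set
$S\subset[-1,1]^n$ of bounded complexity is the union of the images of at most
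$C$ maps $\psi:(0,1)^n\to S$ of class $C^r$ whose derivatives of order at most
$r$ are bounded by $1$.
\end{itemize}

\begin{lemma}\label{image}
If $G:I\to\R^e$, $e\le n$, is a polynomial map of bounded degree, then
$|G(I)|\approx J(G)$.
\end{lemma}

\begin{proof}
Choose a minor and a point at which $J(G)$ is attained, and restrict $G$ to the
corresponding $e$-dimensional coordinate slice through this point. By the
equivalence of norms on polynomials, the integral of the absolute value of the
minor over the slice is $\gtrsim J(G)$. By the area formula and B\'ezout's
theorem it is $\lesssim|G(I)|$.

Conversely, let $\Sigma$ consist of the lexicographically first point of each
fiber of $G$ in $I$. This set has bounded complexity and is mapped bijectively
onto $G(I)$, so that $\dim\Sigma\le e$. The area formula and (F2) give
$|G(I)|\lesssim J(G)\mathcal H^e(\Sigma)\lesssim J(G)$.
\end{proof}

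For the next three lemmas we fix polynomial maps $P_j:\R^n\to\R^{n_j}$ of
degree at most $N$ which are $M$-Lipschitz on $[-1,1]^n$. Constants may depend
on $n,m,N,M$, but not otherwise on the $P_j$. Let $Q=[-1/2,1/2]^n$ and
$0<\delta<1/2$. We write $\cN(A)$ for the number of half-open cubes of the
standard grid of side $\delta$ which meet $A$. Thus
$\cN(Q)\le\delta^{-2n}$ and
$\delta^e\cN(A)\le|A^\delta|\lesssim\delta^e\cN(A)$ for $A\subset\R^e$. A set
is \emph{$\delta$-discrete} if it is nonempty and has at most one point in each
grid cube.

We first cut a semialgebraic set into a few pieces over which its fibers have
nearly constant size.

\begin{lemma}\label{regular}
Let $T\subset Q$ be nonempty and of complexity at most $\kappa$. Then $T$ is a
union of at most $\Lambda=C(\log\frac1\delta)^C$ sets $S'$ of complexity at
most $\kappa'$, each of which satisfies
\begin{equation}\label{reg}
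\frac{\cN(B)}{\cN(T)}\le\Lambda\,\frac{\cN(P_jB)}{\cN(P_jS')}
\qquad\text{for all }B\subset S'\text{ and all }j .
\end{equation}
Here $C$ and $\kappa'$ depend on $\kappa$, but not on $T$ or $\delta$.
\end{lemma}

\begin{proof}
We need a semialgebraic substitute for volume. A subset of $\R$ \emph{contains
an $\ell_1$-tower} if it contains an interval of length $\ell_1$. A set
$F\subset\R^n$ \emph{contains an $(\ell_1,\dots,\ell_n)$-tower} if
\[
F'=\{x'\in\R^{n-1}:\ \{x_n:(x',x_n)\in F\}
\text{ contains an interval of length }\ell_n\}
\]
contains an $(\ell_1,\dots,\ell_{n-1})$-tower. Let $v(F)$ be the supremum of
$\ell_1\cdots\ell_n$ over these towers. If $F\subset[-1,1]^n$ has bounded
complexity and $|F|\gtrsim\delta^{A}$ with $A$ fixed, then
\begin{equation}\label{tower}
v(F)\le|F|\lesssim(\log\tfrac1\delta)^n\,v(F).
\end{equation}
The first inequality is Fubini's theorem. For the second, the slices in the
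$x_n$ direction of measure less than $2^{-n}|F|$ account for at most half of
$|F|$. Hence, for some $\ell$, those of measure in $[\ell,2\ell)$ account for
$\gtrsim|F|/\log\frac1\delta$. By (F1) each of these contains an interval of
length $\ell_n=c\ell$. So $\ell_n|F'|\gtrsim|F|/\log\frac1\delta$. Since $F'$
has bounded complexity, \eqref{tower} follows by induction on $n$.

For $z\in T$ put
\[
F_{j,z}=\{z'\in T^\delta:\ |P_jz'-P_jz|<(M+1)\delta\}.
\]
This set contains $\{z\}^\delta$, so \eqref{tower} applies to it. Partition $T$
according to the dyadic sizes of the $m$ numbers $v(F_{j,z})$. There are
$O((\log\frac1\delta)^m)$ pieces, and they have bounded complexity by (F1). For
each piece $S'$ there are numbers $\beta_j$ with
$\beta_j\le|F_{j,z}|\lesssim(\log\frac1\delta)^n\beta_j$ for all $z\in S'$.

Let $B\subset S'$. For every grid cube meeting $P_jB$ select one $z\in B$ with
$P_jz$ in that cube. The selected sets $F_{j,z}$ cover $B^\delta$, whence
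\[
\delta^n\cN(B)\lesssim(\log\tfrac1\delta)^n\beta_j\,\cN(P_jB).
\]
They also have bounded overlap and lie in $T^\delta$. For $B=S'$ this gives
$\beta_j\cN(P_jS')\lesssim\delta^n\cN(T)$, and \eqref{reg} follows.
\end{proof}

The next lemma is the two-ends reduction. It is important that the set $B$ in
\eqref{selb} may be far more complex than $S'$.

\begin{lemma}\label{select}
Given $\kappa_0\in\N$, a function $\Gamma:\N\to\N$ and $\eta>0$, there are
$\kappa^*=\kappa^*(\kappa_0,\Gamma,\eta)$ and $\delta_0>0$ such that the
following holds for $\delta<\delta_0$ and $0\le t\le1$. Let $S\subset Q$ have
complexity at most $\kappa_0$ and let $R\subset S$ be $\delta$-discrete. Then
there are $\kappa\le\kappa^*$ and a set $S'\subset S$ of complexity at most
$\kappa$ such that $Y=R\cap S'$ is nonempty,
\begin{equation}\label{sela}
\frac{\#Y}{\#R}\ge\delta^\eta\Big(\frac{\cN(S')}{\cN(S)}\Big)^t,
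\end{equation}
and, for all $j$ and all nonempty $B\subset S'$ of complexity at most
$\Gamma(\kappa)$,
\begin{equation}\label{selb}
\frac{\#\{z\in Y:\dist(P_jz,P_jB)<\delta\}}{\#Y}
\le\delta^{-\eta}\Big(\frac{\cN(P_jB)}{\cN(P_jS')}\Big)^t .
\end{equation}
\end{lemma}

\begin{proof}
Define $\kappa_0\le\kappa_1\le\cdots$ as follows. Given $\kappa_i$, let
$\kappa_i'$ be the bound furnished by Lemma \ref{regular}. By (F1) we may
choose $\kappa_{i+1}\ge\kappa_i$ to bound the complexity of
\[
\widetilde B=\{z\in S':\dist(P_jz,P_jB)<\delta\}
\]
whenever $S'$ and $B$ have complexities at most $\kappa_i'$ and
$\Gamma(\kappa_i')$, respectively. Let $M_i$ be the maximum of
$\#(R\cap T)\,\cN(T)^{-t}$ over nonempty $T\subset S$ of complexity at most
$\kappa_i$; only finitely many values compete. The $M_i$ increase with $i$ and
lie between $\delta^{2n}\#R$ and $\#R$. Therefore
\[
M_{i+1}\le\delta^{-\eta/2}M_i\qquad\text{for some }i\le4n/\eta .
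\]
Put $\kappa=\kappa_i'$, which is at most
$\kappa^*:=\max_{i'\le4n/\eta}\kappa'_{i'}$.

Let $T$ realize $M_i$. Among the pieces of $T$ in Lemma \ref{regular} choose
$S'$ so that $Y=R\cap S'$ has at least $\Lambda^{-1}\#(R\cap T)$ points. Since
$S$ competes in the definition of $M_i$,
\[
\#Y\ge\Lambda^{-1}\,\#R\,\big(\cN(T)/\cN(S)\big)^t .
\]
This gives \eqref{sela} for small $\delta$. Since $\widetilde B$ competes in
the definition of $M_{i+1}$, we get from \eqref{reg}
\[
\#(R\cap\widetilde B)
\le\delta^{-\eta/2}\,\#(R\cap T)\Big(\frac{\cN(\widetilde B)}{\cN(T)}\Big)^t
\le\delta^{-\eta/2}\Lambda^2\,\#Y
\Big(\frac{\cN(P_j\widetilde B)}{\cN(P_jS')}\Big)^t .
\]
Finally $\cN(P_j\widetilde B)\lesssim\cN(P_jB)$, and \eqref{selb} follows for
small $\delta$.
\end{proof}

We now let $t$ run from $0$ to $1$.

\begin{lemma}\label{chain}
Given $\kappa_0\in\N$ and $0<\eta<1$, there are $\bar\kappa$ and $\delta_0>0$
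such that the following holds for $\delta<\delta_0$. If $S_0\subset Q$ has
complexity at most $\kappa_0$ and $X\subset S_0$ is $\delta$-discrete, then
some nonempty $S\subset S_0$ of complexity at most $\bar\kappa$ satisfies
\begin{equation}\label{discrete}
\frac{\#X}{\prod_j\cN(P_jX)^{c_j}}
\le\delta^{-\eta}\frac{\cN(S)}{\prod_j\cN(P_jS)^{c_j}}\,.
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
L=\lceil4n/\eta\rceil,\quad t_l=\frac lL,\quad
\eta'=\frac\eta{4(m+1)L},\quad E=1+\eta'\log\frac1\delta .
\]
Let $\Gamma_{L-1}$ be a constant function bounding the complexity of a point.
For $l=L-2,\dots,0$ define
$\Gamma_l(\kappa)=\kappa^*(\kappa,\Gamma_{l+1},\eta')$.

We construct a tree of \emph{cells} $(Y,S,\kappa)$, where
$\emptyset\ne Y\subset X\cap S$ and $S$ has complexity at most $\kappa$. The
only cell of level $0$ is $(X,S_0,\kappa_0)$. Let $(Y,S,\kappa)$ have level
$l\le L-2$. Apply Lemma \ref{select} to $R_1=Y\subset S$, with the parameters
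$\kappa,\Gamma_{l+1},\eta',t_{l+1}$. This produces a set $S_1$, a bound for its
complexity, and $Y_1=R_1\cap S_1$; these form the first child. Apply the lemma
again to $R_2=R_1\setminus Y_1\subset S$, and continue until $Y$ is exhausted.
The children of a cell of level $L-1$ are given by $Y_i=S_i=\{z\}$, $z\in Y$.

In either case the $Y_i$ partition $Y$, and the sets $S_i\subset S$ have
complexity at most $\Gamma_l(\kappa)$. All complexities in the tree are bounded
by a number $\bar\kappa$ independent of $\delta$, $X$ and $S_0$. Hence one
$\delta_0$ serves for all these applications of Lemma \ref{select}.

Fix a cell of level $l\le L-1$, and give its children the weights
$w_i=\#Y_i/\#Y$. We claim first that
\begin{equation}\label{up}
\sum_iw_i\log\frac{\#Y}{\#Y_i}
\le t_{l+1}\sum_iw_i\log\frac{\cN(S)}{\cN(S_i)}+E .
\end{equation}
For $l=L-1$ this holds because $\#Y\le\cN(S)$. For $l\le L-2$ it follows from
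\eqref{sela}. Indeed, the numbers $r_i=\#R_i/\#Y$ satisfy $w_i=r_i-r_{i+1}$, so
that
\[
\sum_iw_i\log\frac1{r_i}\le\int_0^1\log\frac1r\,dr=1 .
\]

Next fix $j$. Let $p$ be the distribution of the grid cube containing $P_jz$
when $z$ is uniformly distributed in $Y$, and let
$H_j(Y)=-\sum_qp(q)\log p(q)$ be its entropy. If $p_i$ is the corresponding
distribution for $Y_i$, then $p=\sum_iw_ip_i$. By Jensen's inequality,
\begin{align*}
H_j(Y)-\sum_iw_iH_j(Y_i)&=\sum_iw_i\sum_qp_i(q)\log\frac{p_i(q)}{p(q)}\\
&\ge\sum_iw_i\log\frac1{p(\operatorname{supp}p_i)}\,.
\end{align*}
If $P_jz$ lies in a cube of $\operatorname{supp}p_i$, then
$\dist(P_jz,P_jS_i)<\delta$. For $l\ge1$ our cell was itself produced by Lemma
\ref{select}, with $\Gamma_l$ and $t_l$. We may therefore use \eqref{selb} with
$B=S_i$, and obtain
\begin{equation}\label{down}
H_j(Y)-\sum_iw_iH_j(Y_i)
\ge t_l\sum_iw_i\log\frac{\cN(P_jS)}{\cN(P_jS_i)}-E .
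\end{equation}
This is also true for $l=0$, since $t_0=0$.

Let $a_l$ and $a_{j,l}$ be the averages of $\log\cN(S)$ and $\log\cN(P_jS)$
over the cells of level $l$, with weights $\#Y/\#X$. Then $a_L=a_{j,L}=0$.
Average \eqref{up} and \eqref{down} over each level, and sum by parts in $l$.
The result is
\begin{align*}
\log\#X&\le\sum_{l=0}^{L-1}t_{l+1}(a_l-a_{l+1})+LE
=\frac{a_0}L+\frac1L\sum_{l=1}^La_l+LE,\\
H_j(X)&\ge\sum_{l=0}^{L-1}t_l(a_{j,l}-a_{j,l+1})-LE
=\frac1L\sum_{l=1}^La_{j,l}-LE .
\end{align*}
As $H_j(X)\le\log\cN(P_jX)$, the logarithm of the left side of
\eqref{discrete} is at most
\[
\frac1L\sum_{l=1}^L\Big(a_l-\sum_jc_ja_{j,l}\Big)+\frac{a_0}L+(m+1)LE .
\]
Since $a_0\le2n\log\frac1\delta$, the last two terms add up to at most
$\eta\log\frac1\delta$ for small $\delta$. The first term is an average of
$\log\cN(S)-\sum_jc_j\log\cN(P_jS)$ over the cells. Hence one of the cells
satisfies \eqref{discrete}.
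\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $\eta=\eps/(2n+2)$, $\rho=\delta^\eta$ and $N=\lceil(n+2)/\eta\rceil$, so
that $\rho^N\le\delta^{n+2}$. Cover $K$ by $O(\rho^{-n})$ cubes of side $\rho$.
One of them, $q$, satisfies
$|(\Omega\cap q)^\delta|\gtrsim\rho^n|\Omega^\delta|$. We take its center as
the origin. For small $\delta$ the double cube $2q$ lies in $Q$ and in a fixed
compact subset of $U$.

Let $P_j$ and $\tilde g$ be the Taylor polynomials of degree $N$ of $\pi_j$ and
$g$ at the origin. Their coefficients are bounded, and they approximate $\pi_j$
and $g$ in $C^1(2q)$ with error $O(\delta^{n+2})$. The set
\[
S_0=\{z\in q:|\tilde g(z)|\ge\inf_\Omega|g|-\delta\}
\]
has bounded complexity and contains $\Omega\cap q$. Let $X$ consist of one
point of $\Omega\cap q$ from each grid cube which meets this set. Then
\begin{equation}\label{Xbounds}
|\Omega^\delta|\lesssim\rho^{-n}\delta^n\,\#X,\qquad
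\delta^{n_j}\cN(P_jX)\lesssim|(\pi_j\Omega)^\delta| .
\end{equation}
Let $S\subset S_0$ be given by Lemma \ref{chain}.

Apply (F3) to $S^\delta$, with $r=N+1$. One of the maps $\psi$ has
$|\det D\psi(u_0)|\gtrsim|S^\delta|$ at some point $u_0$. Restrict $\psi$ to a
closed cube of side $\rho$ containing $u_0$, and rescale that cube to $I$. Let
$\Phi$ be the Taylor polynomial of degree $N$ of the rescaled map, taken at the
center of $I$. The error in $C^1(I)$ is $O(\delta^{n+2})$. Consequently $D\Phi$
is bounded, $\Phi(I)\subset S^{2\delta}\subset2q$, and
\begin{equation}\label{Phi1}
J(\Phi)\gtrsim\rho^n\delta^n\cN(S).
\end{equation}
These facts imply \eqref{side}. By Lemma \ref{image},
\begin{equation}\label{Phi2}
J(\pi_j\circ\Phi)\lesssim|P_j(\Phi(I))|+\delta^{n+2}
\lesssim\delta^{n_j}\cN(P_jS).
\end{equation}
Combining \eqref{discrete}, \eqref{Xbounds}, \eqref{Phi1} and \eqref{Phi2}, we
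obtain \eqref{concl} with the factor
$C\rho^{-2n}\delta^{-\eta}=C\delta^{-(2n+1)\eta}$. This is at most
$\delta^{-\eps}$ for small $\delta$.
\end{proof}

\section{Applications}\label{applsect}

\subsection*{Nonlinear Brascamp--Lieb inequalities}
Fix $z_0\in U$. Let $\cP$ be the set of $c\in[0,1]^m$ with the following
property. For every $N$ and every $\eps>0$ there are a neighborhood $W$ of
$z_0$ and a constant $C$ such that
\begin{equation}\label{test}
J(\Phi)^{1+\eps}\le C\prod_jJ(\pi_j\circ\Phi)^{c_j}
\end{equation}
for all polynomial maps $\Phi:I\to W$ of degree at most $N$. We always take $W$
relatively compact in $U$, so that the derivatives of these maps are bounded.
In particular $J(\pi_j\circ\Phi)\lesssim1$, which shows that $\cP$ is closed.
Taking geometric means shows that it is convex.

We shall repeatedly \emph{shrink $\Phi$ by a factor $\rho\le1$}. This means
restricting $\Phi$ to a subcube of side $\rho$ containing a point where
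$J(\Phi)$ is attained, and rescaling the subcube to $I$. The new map $\Psi$
satisfies
\[
J(\Psi)=\rho^nJ(\Phi),\qquad J(\pi_j\circ\Psi)\le J(\pi_j\circ\Phi),
\]
and the derivatives of order $r$ of $\pi_j\circ\Psi$ are $O(\rho^r)$. Shrinking
by a fixed factor allows us to assume that $J(\Phi)$ is small.

\begin{corollary}\label{BL}
A point $c\in[0,1]^m$ lies in $\cP$ if and only if for every $\eps>0$ there are
a neighborhood $W$ of $z_0$ and a constant $C$ such that
\begin{equation}\label{BLineq}
|\Omega|\le C\delta^{-\eps}\prod_j|(\pi_j\Omega)^\delta|^{c_j}
\end{equation}
for all measurable $\Omega\subset W$ and $0<\delta<1$.
\end{corollary}

The inequalities of \cite{BBFL}, \cite{BBBCF} assume that the Brascamp--Lieb
constant of the linear maps $D\pi_j(z_0)$ is finite. Here it may be infinite,
as it is whenever curvature matters.

\begin{proof}
Let $c\in\cP$, and take $N$ from Theorem \ref{main}. Apply that theorem with
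$U$ replaced by a neighborhood on which \eqref{test} holds, and with $K$ a
compact neighborhood of $z_0$. By \eqref{side} and \eqref{test},
\[
0<J(\Phi)\lesssim\delta^{-(n+1)\eps}\prod_jJ(\pi_j\circ\Phi)^{c_j}.
\]
So \eqref{concl} gives \eqref{BLineq}, with $(n+2)\eps$ in place of $\eps$. The
range $\delta\ge\delta_0$ is trivial.

For the converse fix $N$ and $\eps<1$. Choose $A\ge1$ with $Ac_j\ge3$ whenever
$c_j>0$. Let $W$ be a neighborhood on which \eqref{BLineq} holds with
$\eps/(2A)$ in place of $\eps$. Suppose that $\Phi:I\to W$ has degree at most
$N$ and that $\tau=J(\Phi)>0$ is small. Shrink $\Phi$ by the factor
$\tau^{\eps/(2n)}$ to get $\Psi$, and put $\Omega=\Psi(I)$, $\delta=\tau^A$.
Each $\pi_j\circ\Psi$ is within $O(\delta)$, in $C^1$, of a polynomial map of
bounded degree. Lemma \ref{image} and (F2) therefore give
\[
|\Omega|\gtrsim\tau^{1+\eps/2},\qquad
|(\pi_j\Omega)^\delta|\lesssim J(\pi_j\circ\Phi)+\tau^A .
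\]
Hence $\tau^{1+\eps}\lesssim\prod_j(J(\pi_j\circ\Phi)+\tau^A)^{c_j}$. All the
factors are bounded, so for small $\tau$ this forces
$J(\pi_j\circ\Phi)\ge\tau^A$ whenever $c_j>0$. Now \eqref{test} follows.
\end{proof}

We also need a version for functions. Let $\zeta_\delta\ge0$ be a standard
mollifier supported within distance $\delta$ of the origin. Suppose that all
$c_j<1$, and that $|\Omega|\le B\prod_j|(\pi_j\Omega)^\delta|^{c_j}$ for all
measurable subsets $\Omega$ of some measurable set $W$. Then, for arbitrary
measurable sets $E_j$,
\begin{equation}\label{moll}
\int_W\prod_j(\zeta_\delta*1_{E_j})(\pi_jz)\,dz
\lesssim B\prod_j|E_j|^{c_j}.
\end{equation}
Indeed, by Chebyshev's inequality the $\delta$-neighborhood of
$\{\zeta_\delta*1_{E_j}>\lambda_j\}$ has measure $O(|E_j|/\lambda_j)$, and
$\prod_j\lambda_j^{-c_j}$ is integrable over $[0,1]^m$.

\subsection*{Generalized Radon transforms}
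Let $\gamma$ be smooth near $z_0=(x_0,0)\in\R^d\times\R^k$, with values in
$\R^d$ and $\gamma(x,0)=x$. Every incidence manifold in $\R^d\times\R^d$ whose
two projections are submersions has this form in suitable local coordinates.
The \emph{type set} $\cT$ consists of the points $(1/p,1/q)\in[0,1]^2$ for
which the operator \eqref{radon} maps $L^p$ to $L^q$ whenever
$\chi\in C^\infty_c$ is supported sufficiently close to $z_0$. We take $m=2$,
$n=d+k$ and
\[
\pi_1(x,t)=x,\qquad\pi_2(x,t)=\gamma(x,t),\qquad c=(1-1/q,\,1/p),
\]
and in this way regard $\cP$ as a set of points $(1/p,1/q)$.

\begin{corollary}\label{type}
We have $\operatorname{int}\cP\subset\cT\subset\cP$. In particular, the closure
of the type set is $\cP$.
\end{corollary}

To remove the factor $\delta^{-\eps}$ we use the following alternative from
\cite[\S8]{CNSW}. Either there is a submanifold $\Sigma\ni x_0$ of positive
codimension such that, for every $A$,
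\begin{equation}\label{invariant}
\dist(\gamma(x,t),\Sigma)=O\big((|x-x_0|+|t|)^A\big),\qquad x\in\Sigma ;
\end{equation}
or there is a $\sigma>0$ such that $\cR$ maps $L^2$ to the Sobolev space
$L^2_\sigma$ for all $\chi(x,t)=\chi_1(x)\chi_2(t)$ supported near $z_0$.

\begin{proof}
An $L^p\to L^q$ bound, applied to indicator functions, gives \eqref{BLineq}.
Thus $\cT\subset\cP$. Since $\cT$ contains the triangle $q\le p$, the closed
convex set $\cP$ is the closure of its interior. It remains to consider
interior points with $p<q$, that is, with $c_1+c_2>1$.

Let $c$ be such a point, and suppose that \eqref{invariant} holds. Put
$\delta=\rho^A$, let $E$ be the $\delta$-neighborhood of
$\{x\in\Sigma:|x-x_0|<\rho\}$, and let $\Omega=E\times\{|t|<\rho\}$. Then
$|(\pi_j\Omega)^\delta|\lesssim|E|\lesssim\delta$, and \eqref{BLineq} yields
$\rho^k\lesssim\delta^{c_1+c_2-1-\eps}$. For small $\eps$ and large $A$ this
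fails as $\rho\to0$.

So the second alternative holds. As $\cR$ is an average of weighted
compositions with diffeomorphisms, it is also bounded on $L^2_{-1}$. After
decreasing $\sigma$ we get $\cR:L^2_{-\sigma}\to L^2_\sigma$ by interpolation.
Given $0<\theta<1$, let $\eps=(1-\theta)\sigma$. Take $\chi\ge0$ of product
form, positive at $z_0$ and supported where \eqref{BLineq} holds. Let
$E_1,E_2$ lie in a fixed ball and put $H=|E_1|^{c_1}|E_2|^{c_2}$. Replacing
$1_{E_j}$ by $\zeta_\delta*1_{E_j}$ and using \eqref{moll}, we find
\[
\langle\cR1_{E_2},1_{E_1}\rangle\lesssim\delta^{-\eps}H+\delta^\sigma,
\qquad0<\delta<1 .
\]
The choice $\delta=H^{1/\sigma}$ bounds the left side by $CH^\theta$ if $H<1$,
and this bound is trivial otherwise. Thus $\cR$ is of restricted weak type at
$\theta c$. Every interior point of $\cP$ with $p<q$ has this form, and the
Marcinkiewicz interpolation theorem gives strong type at all these points.
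Cutoffs with smaller support are dominated by multiples of $\chi$.
\end{proof}

For analytic $\gamma$ the criterion becomes algebraic. An \emph{arc} is a
polynomial map $\Phi:\R\times\R^n\to\R^n$, $(\tau,u)\mapsto\Phi(\tau,u)$, with
$\Phi(0,u)\equiv z_0$ and $\det D_u\Phi\not\equiv0$. Let $\tau^{\nu_0}$ be the
largest power of $\tau$ dividing $\det D_u\Phi$. For $j=1,2$ let $\tau^{\nu_j}$
be the largest power dividing all $d\times d$ minors of $D_u(\pi_j\circ\Phi)$.
Since $\pi_j$ is a submersion, it can be completed to a coordinate system, and
a Laplace expansion shows that $\nu_j\le\nu_0$.

\begin{corollary}\label{analytic}
If $\gamma$ is real analytic, then $(1/p,1/q)\in[0,1]^2$ lies in the closure of
$\cT$ if and only if
\begin{equation}\label{arc}
\Big(1-\frac1q\Big)\nu_1+\frac1p\,\nu_2\le\nu_0\qquad\text{for every arc.}
\end{equation}
\end{corollary}

\begin{proof}
Along an arc we have $J(\Phi(\tau,\cdot))\approx\tau^{\nu_0}$ and
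$J(\pi_j\circ\Phi(\tau,\cdot))\approx\tau^{\nu_j}$ as $\tau\to0^+$. So
\eqref{test} implies \eqref{arc}.

Assume \eqref{arc} and fix $N,\eps$. Choose rational numbers $c_j'$ with
$c_j/(1+\eps)\le c_j'<c_j$ if $c_j>0$, and $c_j'=0$ otherwise. For a polynomial
map $\Phi$ of degree at most $N$, let $F_0(\Phi)$ and $F_j(\Phi)$ be the sums
of the squared $L^2(I)$ norms of the maximal minors of $D\Phi$ and of
$D(\pi_j\circ\Phi)$. These are analytic functions of the coefficients of $\Phi$
near the constant map $z_0$. Hence the set
$\{F_0>F_1^{c_1'}F_2^{c_2'}\}$ is semianalytic.

Suppose that the constant map lies in its closure. By the curve selection lemma
\cite{Lo} there is an analytic curve $\tau\mapsto\Phi(\tau,\cdot)$ which starts
at the constant map and lies in the set for small $\tau>0$. Its orders satisfy
\[
0<\nu_0\le c_1'\nu_1+c_2'\nu_2<c_1\nu_1+c_2\nu_2<\infty .
\]
Truncating its Taylor series in $\tau$ at an order greater than $\nu_0$ leaves
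$\nu_0,\nu_1,\nu_2$ unchanged, and gives an arc violating \eqref{arc}.

Thus $F_0\le F_1^{c_1'}F_2^{c_2'}$ whenever $\Phi(I)$ is close to $z_0$. Since
$J(\Phi)^2\lesssim F_0$ and $F_j\lesssim J(\pi_j\circ\Phi)^2\lesssim1$, this
implies \eqref{test}.
\end{proof}

\subsection*{Commutators}
A polynomial map, unlike a general set, can be differentiated. This gives a way
to verify \eqref{test}. Suppose that $U$ is bounded and that the $\pi_j$ are
submersions near $\overline U$, with fibers of dimension $k_j\ge1$.

\begin{lemma}\label{fields}
Fix $N,s\in\N$ and $0<\eps<1$. Let $\Phi:I\to U$ be a polynomial map of degree
at most $N$ with $J(\Phi)>0$. Then there are a point $z\in\Phi(I)$, a centered
ellipsoid $\cB\subset\R^n$ of bounded diameter, and smooth frames
$X_{j,1},\dots,X_{j,k_j}$ of $\ker D\pi_j$ near $z$, with the following
properties. The values at $z$ of these vector fields, and of their commutators
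of length at most $s$, lie in $\cB$. Moreover, with
$V_j=|X_{j,1}(z)\wedge\dots\wedge X_{j,k_j}(z)|$,
\begin{equation}\label{Bbounds}
J(\Phi)^{1+\eps}\lesssim|\cB|\lesssim V_j\,J(\pi_j\circ\Phi).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\tau=J(\Phi)$ is small. Shrink $\Phi$ by the factor
$\tau^{\eps/n}$ to get $\Psi$. As $\pi_j$ is a submersion, a Laplace expansion
gives $J(\pi_j\circ\Psi)\gtrsim J(\Psi)\ge\tau^2$. Every maximal minor of
$D(\pi_j\circ\Psi)$ is within $O(\tau^3)$, in $C^s(I)$, of a polynomial of
bounded degree. Hence its $C^s$ norm is $O(J(\pi_j\circ\Psi))$.

Let $\Delta_j$ be a minor which attains $J(\pi_j\circ\Psi)$, and let
$\Delta_0=\det D\Psi$. For polynomials of bounded degree, the supremum norm of
a product is comparable to the product of the supremum norms. So there is a
single point $u\in I$ at which
\[
|\Delta_0(u)|\approx J(\Psi),\qquad|\Delta_j(u)|\approx J(\pi_j\circ\Psi)
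\quad(1\le j\le m).
\]
For each of the $k_j$ variables $u_i$ whose column does not occur in
$\Delta_j$, consider the vector field in $\ker D(\pi_j\circ\Psi)$ which differs
from $\partial/\partial u_i$ by a combination of the directions occurring in
$\Delta_j$. By Cramer's rule its coefficients are, up to sign, quotients of
maximal minors by $\Delta_j$. Their derivatives of order at most $s$ are
therefore $O(1)$ at $u$, and so are the commutators of length at most $s$.

Let $z=\Psi(u)$, let the $X_{j,i}$ be the images of these fields under the
local diffeomorphism $\Psi$, and let $\cB$ be the image under $D\Psi(u)$ of a
sufficiently large ball. Then $|\cB|\approx|\Delta_0(u)|\approx\tau^{1+\eps}$.
Up to sign, $\Delta_0$ is the determinant of the $X_{j,i}$ together with the
columns of $D\Psi$ whose indices occur in $\Delta_j$. Hence
$|\Delta_0(u)|\approx V_j|\Delta_j(u)|$, and \eqref{Bbounds} follows.
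\end{proof}

Let $b_j\ge0$, $b=\sum_jb_j>1$ and $c_j=b_j/(b-1)$. From \eqref{Bbounds} we
obtain, for $\omega\ge0$, the implication
\begin{equation}\label{crit}
\omega^{b-1}\prod_jV_j^{b_j}\lesssim|\cB|\quad\Longrightarrow\quad
\omega\,J(\Phi)^{1+\eps}\lesssim\prod_jJ(\pi_j\circ\Phi)^{c_j}.
\end{equation}

\medskip\noindent{\it Remark.}
Suppose that the fibers are the integral curves of nonvanishing fields $Z_j$.
Then $X_{j,1}=a_jZ_j$, where $a_j\circ\Psi$ is $\Delta_0/\Delta_j$ times a
smooth nonvanishing function of $\Psi$. The function $a_j(z)/(a_j\circ\Psi)$
has bounded derivatives at $u$, so we may replace $X_{j,1}$ by the constant
multiple $a_j(z)Z_j$. If some $n$ commutators of the $Z_j$ span at $z_0$, and
$Z_j$ occurs $b_j$ times in them, then $\prod_jV_j^{b_j}\lesssim|\cB|$. By
\eqref{crit} and Corollary \ref{type} we recover the estimates of Tao and
Wright \cite{TW}.

\medskip

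From now on $\gamma(x,t)=x+\varphi(t)$ and $k<d$. The fields in Lemma
\ref{fields} then have the form
\[
X_{1,i}=a_{1,i}\cdot\partial_t,\qquad
X_{2,i}=a_{2,i}\cdot\partial_t-d\varphi[a_{2,i}]\cdot\partial_x ,
\]
with $\R^k$-valued functions $a_{j,i}$ of $(x,t)$. Let $\cE_j\subset\R^k$ be
the image of the Euclidean unit ball under the matrix with columns
$a_{j,i}(z)$. This ellipsoid has bounded diameter, and $|\cE_j|\approx V_j$. At
$z=(x,t)$, call a vector in $\R^d$ \emph{admissible of order $l$}, where
$2\le l\le s$, if it equals
\[
d^l\varphi(t)[v_1,\dots,v_l]\quad\text{with}\quad
v_1\in\cE_1,\ \ v_2\in\cE_2,\ \ v_3,\dots,v_l\in\cE_1\cup\cE_2 .
\]
Let $y_{k+1},\dots,y_d$ be admissible. Suppose that for each $l<s$ those of
order at most $l$, together with the $\partial_i\varphi(t)$, span all
$\partial^\alpha\varphi(t)$ with $1\le|\alpha|\le l$. We claim that
\begin{equation}\label{det}
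V_1V_2\,|\det(\partial_1\varphi(t),\dots,\partial_k\varphi(t),
y_{k+1},\dots,y_d)|\lesssim|\cB| .
\end{equation}

To prove this put $T_\alpha=\partial^\alpha\varphi\cdot\partial_x$. These
fields commute, and $[\partial_{t_i},T_\alpha]=T_{\alpha+e_i}$. Let $\cD_l$ be
the $C^\infty$-module generated by the $\partial_{t_i}$ and the $T_\alpha$ with
$1\le|\alpha|\le l$. Then $[\cD_1,\cD_l]\subset\cD_{l+1}$ and
\[
[X_{1,i},X_{2,i'}]\equiv-d^2\varphi[a_{1,i},a_{2,i'}]\cdot\partial_x
\pmod{\cD_1}.
\]
Moreover, for any smooth $\R^k$-valued functions $v_1,\dots,v_l$,
\[
\big[X_{j,i},\,d^l\varphi[v_1,\dots,v_l]\cdot\partial_x\big]\equiv
d^{l+1}\varphi[v_1,\dots,v_l,a_{j,i}]\cdot\partial_x\pmod{\cD_l}.
\]
By induction and multilinearity, $y\cdot\partial_x\in C\cB+\cD_{l-1}(z)$
whenever $y$ is admissible of order $l$. Now form the determinant of the $2k$
vectors $X_{j,i}(z)$ and of representatives in $C\cB$ of the
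$y_i\cdot\partial_x$. It is $O(|\cB|)$. By the spanning assumption, the
corrections in $\cD_{l-1}(z)$ can be removed by column operations. What remains
is comparable to the left side of \eqref{det}.

\subsection*{Integrals over monomial surfaces}
Let $\cA$ be a set of $d$ nonzero multiindices in $k$ variables which contains
$e_1,\dots,e_k$. Assume that $0\ne\beta\le\alpha\in\cA$ implies
$\beta\in\cA$, and let $\varphi(t)=(t^\alpha)_{\alpha\in\cA}$. With
$\one=(1,\dots,1)\in\R^k$, define a polytope in $\R^k\times\R^k$ by the
Minkowski sum
\[
\cK=(\one,\one)+\sum_{\alpha\in\cA,\ |\alpha|\ge2}
\operatorname{conv}\{(\beta,\alpha-\beta):\
0\le\beta\le\alpha,\ \beta\ne0,\alpha\}.
\]

\begin{corollary}\label{monomial}
Let $1\le p<q\le\infty$ and
\[
b_1=\frac{1-1/q}{1/p-1/q},\qquad b_2=\frac{1/p}{1/p-1/q}\,.
\]
Then $(1/p,1/q)$ lies in the closure of $\cT$ if and only if
\[
(b_1\one,b_2\one)\in\cK+[0,\infty)^{2k}.
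\]
\end{corollary}

For the surface in $\R^5$ mentioned at the beginning, the condition reads
$b_1,b_2\ge3$, $b_1+b_2\ge8$. The two resulting vertices lie on neither of the
scaling lines of \cite{G3}.

\begin{proof}
Take $s=\max_\cA|\alpha|$ in Lemma \ref{fields}. Write $\cE_1$ and $\cE_2$ as
images of the unit ball under lower triangular matrices. Denote their columns
by $v_i$ and $v_i'$, and their diagonal entries by $\lambda_i>0$ and
$\mu_i>0$. These entries are bounded, $V_1\approx\prod\lambda_i$ and
$V_2\approx\prod\mu_i$. For each $\alpha\in\cA$ with $|\alpha|\ge2$ choose
$\beta$ as in the definition of $\cK$, and let
\[
y_\alpha=\prod_i(v_i\cdot\partial)^{\beta_i}
(v_i'\cdot\partial)^{\alpha_i-\beta_i}\,\varphi(t).
\]
This vector is admissible. It equals
$\lambda^\beta\mu^{\alpha-\beta}\partial^\alpha\varphi(t)$ plus a combination
of lexicographically smaller derivatives of the same order. The
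$\partial^\alpha\varphi$ with $\alpha\in\cA$ form a basis with constant
determinant, and all other derivatives vanish. So \eqref{det} applies, and
gives $\lambda^\xi\mu^{\xi'}\lesssim|\cB|$ for every vertex $(\xi,\xi')$ of
$\cK$. The same then holds for every point of $\cK$. Under the stated condition
we get $V_1^{b_1}V_2^{b_2}\lesssim|\cB|$, and sufficiency follows from
\eqref{crit} and Corollary \ref{type}.

For necessity, consider the fields $\partial_{t_i}$, $\partial_{t_i}-T_{e_i}$
and $T_\alpha$, where $\alpha\in\cA$, $|\alpha|\ge2$. They form a basis of a
nilpotent Lie algebra. Their flows identify $\R^{d+k}$ with the corresponding
group, and Lebesgue measure with Haar measure. For small $\lambda_i,\mu_i>0$
let $B$ be the centered box in the Lie algebra whose sides, in this basis, are
$\lambda_i$, $\mu_i$ and $\max_\beta\lambda^\beta\mu^{\alpha-\beta}$, with
$\beta$ as before. Then $[B,B]\subset CB$, so that
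$\exp(B)\exp(B)\subset\exp(C'B)$ by the Campbell--Hausdorff formula.

Let $\Omega=\exp B$. The fibers of $\pi_1$ and $\pi_2$ through points of
$\Omega$ meet $\exp(C'B)$ in measure $\gtrsim\prod\lambda_i$ and
$\gtrsim\prod\mu_i$, respectively. Thus
$|\pi_1\Omega|\lesssim|B|/\prod\lambda_i$ and
$|\pi_2\Omega|\lesssim|B|/\prod\mu_i$. An $L^p\to L^q$ bound now implies
\[
\prod_i\lambda_i^{b_1}\mu_i^{b_2}\lesssim|B|
\approx\max_{(\xi,\xi')\in\cK}\lambda^\xi\mu^{\xi'} .
\]
Let the $\lambda_i,\mu_i$ be arbitrary positive powers of a small parameter. It
follows that no linear functional separates $(b_1\one,b_2\one)$ strictly from
$\cK+[0,\infty)^{2k}$. This proves the condition on $\cT$, and it persists on
the closure.
\end{proof}

\subsection*{Convolution with affine measure}
Let $\varphi$ be any smooth map from an open subset of $\R^k$ to $\R^d$. Recall
the degrees $l_i$ and their sum $D$, and put $s=l_d\ge2$. For a basis
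$v=(v_1,\dots,v_k)$ of $\R^k$ write
$\partial_v^\alpha=\prod_i(v_i\cdot\partial)^{\alpha_i}$. Define $w(t)\ge0$ by
\begin{equation}\label{affine}
w(t)^{D/k}=\inf_{|\det v|=1}\ \max_{|\alpha^1|=l_1,\dots,|\alpha^d|=l_d}
\big|\det\big(\partial_v^{\alpha^1}\varphi(t),\dots,
\partial_v^{\alpha^d}\varphi(t)\big)\big| .
\end{equation}
Up to constants, $w\,dt$ is the affine measure introduced by Gressman
\cite{G2} in his study of Oberlin's curvature condition. For $k=1$ and $k=d-1$
it is comparable to affine arclength and affine surface measure; see
\cite{DS}, \cite{O}, \cite{G1} for convolution estimates in those cases.

We need one fact from invariant theory, for which we refer to \cite{G2}. In a
finite dimensional representation of $SL(k,\R)$, the infimum of the norm over
an orbit is comparable to $\sum_i|P_i|^{1/\deg P_i}$, where the $P_i$ are
homogeneous generators of the algebra of invariants. Consequently
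\begin{equation}\label{git}
w\approx\sum_i|g_i|^{\beta_i},
\end{equation}
where the sum is finite, $\beta_i>0$, and the $g_i$ are polynomials in the
derivatives of $\varphi$. It is also shown in \cite{G2} that for all $k<d$
there are maps with $w>0$. So $w(t)>0$ unless the Taylor coefficients of
$\varphi$ at $t$ lie in a proper algebraic set.

\begin{corollary}\label{affinecor}
Let $K_0$ be a compact subset of the domain of $\varphi$. The operator
\[
f\mapsto\int_{K_0}f(x+\varphi(t))\,w(t)\,dt
\]
maps $L^p(\R^d)$ to $L^q(\R^d)$ whenever $(1/p,1/q)$ lies in the interior of
the convex hull of the points \eqref{trap}.
\end{corollary}

If $w$ is positive at an interior point of $K_0$, then the examples described
before \eqref{trap} show that this open range cannot be enlarged.

\begin{proof}
Let $\{b_1,b_2\}=\{d/k,(D+k-d)/k\}$, in either order. Then $b_1+b_2-1=D/k$, and
the exponents $c_j=kb_j/D<1$ correspond to the last two points in
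\eqref{trap}. We first show that, in the setting of Lemma \ref{fields},
\begin{equation}\label{wtest}
\big(\inf_{\Phi(I)}w\big)\,J(\Phi)^{1+\eps}
\lesssim J(\pi_1\circ\Phi)^{c_1}J(\pi_2\circ\Phi)^{c_2}.
\end{equation}
By \eqref{crit} it suffices to prove
$w(t)^{D/k}V_1^{b_1}V_2^{b_2}\lesssim|\cB|$ at the point $z=(x,t)$. We may
assume that $w(t)>0$.

Diagonalize $\cE_1$ and $\cE_2$ simultaneously. This gives a basis
$f_1,\dots,f_k$ and numbers $\lambda_i,\mu_i>0$ with
$\max(\lambda_i,\mu_i)=1$, such that $\cE_1$ and $\cE_2$ are the images of the
unit ball under the matrices with columns $\lambda_if_i$ and $\mu_if_i$. In
particular $f_i\in\cE_1\cup\cE_2$. With $h=|\det(f_1,\dots,f_k)|$ and
$\theta_i=\lambda_i\mu_i$ we have
\[
V_1,V_2\lesssim h,\qquad\prod_i\theta_i\approx V_1V_2h^{-2}.
\]

For $2\le l\le s$ let $v(l)$ be the basis consisting of the vectors
$\theta_i^{1/l}f_i$. Then $\partial_{v(l)}^\alpha\varphi(t)$ is admissible
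whenever $|\alpha|=l$. Indeed, it has the form
$(\theta_{i_1}\cdots\theta_{i_l})^{1/l}\,d^l\varphi(t)[f_{i_1},\dots,f_{i_l}]$.
If $\theta_{i_1}$ and $\theta_{i_2}$ are the two largest factors, then
\[
(\theta_{i_1}\cdots\theta_{i_l})^{1/l}\le(\theta_{i_1}\theta_{i_2})^{1/2}
\le\max(\lambda_{i_1}\mu_{i_2},\,\lambda_{i_2}\mu_{i_1}),
\]
and admissibility follows from the symmetry of $d^l\varphi(t)$.

By \eqref{affine} there are multiindices $\alpha^i$ for which the determinant
formed with the basis $v(s)$ is at least $w(t)^{D/k}|\det v(s)|^{D/k}$ in
absolute value. The $\alpha^i$ are then distinct. So for $l<s$ they include all
multiindices of order $l$; let $d_l$ be the number of these. Replacing $v(s)$
by another basis $v'$ in the columns of order $l<s$ multiplies the absolute
value of the determinant by $|\det v'/\det v(s)|^{ld_l/k}$, by the formula for
the determinant of a symmetric power. We use the standard basis for $l=1$ and
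$v(l)$ for $2\le l<s$. Now \eqref{det} applies, and gives
\begin{align*}
|\cB|&\gtrsim w(t)^{D/k}\,V_1V_2\prod_{i=k+1}^d|\det v(l_i)|^{l_i/k}\\
&\approx w(t)^{D/k}\,V_1V_2\,h^{(D-k)/k}(V_1V_2h^{-2})^{(d-k)/k}\\
&=w(t)^{D/k}(V_1V_2)^{d/k}h^{(D+k-2d)/k}.
\end{align*}
Here $D+k-2d=\sum_{i>k}(l_i-2)\ge0$, so we may replace $h$ by $V_1$ or by
$V_2$. This proves \eqref{wtest}.

We next decompose according to the size of the curvature, as is done for
hypersurfaces in \cite{PRS}. By \eqref{git} we may replace $1_{K_0}w$ by
$\chi_0|g|^\beta$. Here $\chi_0\ge0$ is a smooth cutoff, $g$ is smooth,
$|g|\le1$ on the support of $\chi_0$, and $|g|^\beta\lesssim w$. Let
$\chi_1\ge0$ be smooth, supported in $(1/4,2)$ and equal to $1$ on $[1/2,1]$.
For $\ell\ge0$ and sets $E_1,E_2$ in a fixed ball put
\[
\Lambda_\ell=\iint1_{E_1}(x)\,1_{E_2}(x+\varphi(t))\,
\chi_0(t)\chi_1(2^\ell|g(t)|)\,dt\,dx ,
\]
and let $H=|E_1|^{c_1}|E_2|^{c_2}$.

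On the support of this cutoff $w\gtrsim2^{-\ell\beta}$. By \eqref{affine}, with
the standard basis, at each point of the support some directional derivative of
$\xi\cdot\varphi$, of order between $1$ and $s$, has size
$\gtrsim2^{-\ell\beta D/k}|\xi|$. Decompose into cubes of side $c2^{-C\ell}$,
on each of which one derivative does the job. Van der Corput's lemma, or an
integration by parts if the order is $1$, gives
\[
\Big|\int e^{i\xi\cdot\varphi(t)}\chi_0(t)\chi_1(2^\ell|g(t)|)\,dt\Big|
\lesssim2^{C'\ell}|\xi|^{-1/s}.
\]
Hence replacing $1_{E_j}$ by $\zeta_\delta*1_{E_j}$ changes $\Lambda_\ell$ by
$O(2^{C'\ell}\delta^{1/s})$.

Let $\delta\le c2^{-\ell}$ with $c$ small, and apply Theorem \ref{main}, with
the function $g$, to a set $\Omega$ on which $|g|\ge2^{-\ell-2}$. By
\eqref{side} we have $w\gtrsim2^{-\ell\beta}$ on $\Phi(I)$. From \eqref{concl},
\eqref{wtest} and \eqref{moll} we conclude that
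\[
\Lambda_\ell\lesssim2^{\ell\beta}\delta^{-(n+2)\eps}H
+2^{C'\ell}\delta^{1/s},
\]
uniformly in $\ell$.

It follows that $\sum_\ell2^{-\ell\beta}\Lambda_\ell\lesssim H^\theta$ for
every $0<\theta<1$. Indeed, since $\Lambda_\ell\lesssim1$, we may assume that
$H$ is small and discard the terms with $2^{-\ell\beta}\le H$. In the remaining
$O(\log\frac1H)$ terms we take $\delta=H^A$, with $A$ large and independent of
$\eps$, and then choose $\eps$ small.

We have obtained local restricted weak type bounds at points arbitrarily close
to the last two points in \eqref{trap}. Interpolation with the $L^1$ and
$L^\infty$ bounds gives local strong type bounds in the interior of the convex
hull. The operator is a convolution with a compactly supported measure and
$p\le q$, so these bounds can be summed over unit cubes.
\end{proof}

\noindent{\it Remark.}
Finitely many of the inequalities \eqref{arc} suffice in Corollary
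\ref{monomial}. We do not know whether this is so for every real analytic
$\gamma$, that is, whether the closure of the type set is always a polygon.

\begin{thebibliography}{99}

\bibitem{AFKS} N. Alon, E. Fischer, M. Krivelevich and M. Szegedy,
\emph{Efficient testing of large graphs}, Combinatorica 20 (2000), 451--476.

\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real
algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{BBBCF} J. Bennett, N. Bez, S. Buschenhenke, M. Cowling and T. Flock,
\emph{On the nonlinear Brascamp--Lieb inequality}, Duke Math. J. 169 (2020),
3291--3338.

\bibitem{BBFL} J. Bennett, N. Bez, T. Flock and S. Lee, \emph{Stability of the
Brascamp--Lieb constant and applications}, Amer. J. Math. 140 (2018), 543--569.

\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{The
Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct.
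Anal. 17 (2008), 1343--1415.

\bibitem{CC} E. Carlen and D. Cordero-Erausquin, \emph{Subadditivity of the
entropy and its relation to Brascamp--Lieb type inequalities}, Geom. Funct.
Anal. 19 (2009), 373--405.

\bibitem{C1} M. Christ, \emph{Convolution, curvature, and combinatorics: a case
study}, Internat. Math. Res. Notices 1998, 1033--1048.

\bibitem{C2} M. Christ, \emph{Quasiextremals for a Radon-like transform},
arXiv:1106.0722.

\bibitem{CDSS} M. Christ, S. Dendrinos, B. Stovall and B. Street,
\emph{Endpoint Lebesgue estimates for weighted averages on polynomial curves},
Amer. J. Math. 142 (2020), 1661--1731.

\bibitem{CNSW} M. Christ, A. Nagel, E. M. Stein and S. Wainger, \emph{Singular
and maximal Radon transforms: analysis and geometry}, Ann. of Math. 150 (1999),
489--577.

\bibitem{DS} S. Dendrinos and B. Stovall, \emph{Uniform bounds for convolution
and restricted X-ray transforms along degenerate curves}, J. Funct. Anal. 268
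(2015), 585--633.

\bibitem{GMO} S. Gan, D. Maldague and C. Oh, \emph{Sharp local smoothing
estimates for curve averages}, arXiv:2507.09696.

\bibitem{G1} P. T. Gressman, \emph{Uniform sublevel Radon-like inequalities},
J. Geom. Anal. 23 (2013), 611--652.

\bibitem{G2} P. T. Gressman, \emph{On the Oberlin affine curvature condition},
Duke Math. J. 168 (2019), 2075--2126.

\bibitem{G3} P. T. Gressman, \emph{Testing conditions for multilinear
Radon--Brascamp--Lieb inequalities}, arXiv:2201.12201.

\bibitem{G4} P. T. Gressman, \emph{Generalized sublevel estimates for
form-valued functions and related results for Radon-like transforms}, preprint,
2024.

\bibitem{KR} N. H. Katz and K. M. Rogers, \emph{On the polynomial Wolff
axioms}, Geom. Funct. Anal. 28 (2018), 1706--1716.

\bibitem{KLO} H. Ko, S. Lee and S. Oh, \emph{Sharp smoothing properties of
averages over curves}, Forum Math. Pi 11 (2023), e4.

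\bibitem{Lo} S. {\L}ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES
lecture notes, 1965.

\bibitem{O} D. M. Oberlin, \emph{Convolution with measures on hypersurfaces},
Math. Proc. Cambridge Philos. Soc. 129 (2000), 517--526.

\bibitem{PW} J. Pila and A. J. Wilkie, \emph{The rational points of a definable
set}, Duke Math. J. 133 (2006), 591--616.

\bibitem{PRS} M. Pramanik, K. M. Rogers and A. Seeger, \emph{A
Calder\'on--Zygmund estimate with applications to generalized Radon transforms
and Fourier integral operators}, Studia Math. 202 (2011), 1--15.

\bibitem{Se} A. Seeger, \emph{Radon transforms and finite type conditions},
J. Amer. Math. Soc. 11 (1998), 869--897.

\bibitem{St} B. Stovall, \emph{$L^p$ improving multilinear Radon-like
transforms}, Rev. Mat. Iberoam. 27 (2011), 1059--1085.

\bibitem{TW} T. Tao and J. Wright, \emph{$L^p$ improving bounds for averages
along curves}, J. Amer. Math. Soc. 16 (2003), 605--638.

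\bibitem{W} T. Wolff, \emph{An improved bound for Kakeya type maximal
functions}, Rev. Mat. Iberoam. 11 (1995), 651--674.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in
smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
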